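\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\gr}{gr}
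\DeclareMathOperator{\GL}{GL}

\title{Realising Whitehead torsion on topological 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The realisation part of the $s$-cobordism theorem has been known for topological $4$-manifolds only when the fundamental group is good. We prove it for every compact $4$-manifold whose fundamental group satisfies the $K$-theoretic Farrell--Jones conjecture, for instance is hyperbolic or $\mathrm{CAT}(0)$. To do so we attach a growth rate to each Whitehead torsion. We show that torsions of small growth rate are realised whatever the fundamental group, and that torsions in the image of the assembly map have growth rate one.
\end{abstract}

\maketitle

\section{Introduction}

We work with topological manifolds, which are compact and connected unless we say otherwise. They may have boundary and need not be orientable. A cobordism $W\colon M\leadsto N$ has boundary $M\cup(\partial M\times I)\cup N$. It is an \emph{$h$-cobordism} if it deformation retracts to each of $M$ and $N$. It then has a torsion $\tau(W,M)\in\Wh(\pi_1(M))$, and is an \emph{$s$-cobordism} when this vanishes.

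For $\dim M\geq 5$ the $s$-cobordism theorem has two parts: every $s$-cobordism is a product, and every element of the Whitehead group is the torsion of an $h$-cobordism. This paper is about the second part in dimension four.

\begin{question}\label{q}
Let $M$ be a $4$-manifold with fundamental group $\pi$. Is every $x\in\Wh(\pi)$ the torsion of an $h$-cobordism $W\colon M\leadsto N$?
\end{question}

Freedman and Quinn stated that the high-dimensional construction gives a positive answer \cite[p.~102]{FQ}. That construction, however, loses control of $\pi_1(N)$. Kupers and Powell \cite[Theorem~C]{KP}, using work of M.~Cohen \cite{Co} and Rothaus \cite{Ro}, showed that for some torsions it cannot be made to work. The known repair uses the disc embedding theorem, and so requires $\pi$ to be good; see \cite[Lemma~5.8]{HJ}, \cite[Theorem~3.5]{KPR} and the discussion in \cite[\S 3]{KP}. By a recent theorem of Krushkal \cite{Kr26}, amenable groups are good. No other good groups are known, and it has been announced that no group containing a nonabelian free group is good \cite{O}.

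Our main result is that realisation does not need a good group. Write $\cE\pi$ for the classifying space of $\pi$ for the family of virtually cyclic subgroups, and $H^\pi_*(-)$ for equivariant homology with coefficients in the nonconnective $K$-theory of $\Z$ \cite{DL}. The $K$-theoretic Farrell--Jones conjecture predicts in particular that the assembly map
\begin{equation}\label{eq:assembly}
H_1^\pi(\cE\pi)\longrightarrow K_1(\Z\pi)
\end{equation}
is surjective.

\begin{thmx}\label{thm:A}
Let $M$ be a $4$-manifold with fundamental group $\pi$, and let $x\in\Wh(\pi)$ be represented by an element in the image of \eqref{eq:assembly}. Then there is an $h$-cobordism $W\colon M\leadsto N$ with $\tau(W,M)=x$.

In particular, Question~\ref{q} has a positive answer whenever $\pi$ satisfies the $K$-theoretic Farrell--Jones conjecture.
\end{thmx}

So a counterexample to Question~\ref{q} would also be a counterexample to the Farrell--Jones conjecture. Kupers and Powell use realisation to compare $h$-cobordism with $s$-cobordism, and Theorem~\ref{thm:A} gives the following comparison in the topological category. An $h$-cobordism is \emph{inertial} if its ends are homeomorphic relative to the boundary.

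\begin{corx}\label{cor:B}
Let $M$ be a $4$-manifold with fundamental group $\pi$, and suppose that \eqref{eq:assembly} is surjective. Then each $x\in\Wh(\pi)$ determines a $4$-manifold $M_x$, unique up to $s$-cobordism, such that there is an $h$-cobordism $M\leadsto M_x$ with torsion $x$. Moreover, every $4$-manifold $h$-cobordant to $M$ is $s$-cobordant to $M$ if and only if every element of $\Wh(\pi)$ is the torsion of an inertial $h$-cobordism on $M$.
\end{corx}

\begin{example}\,
\begin{itemize}
\item The Farrell--Jones conjecture is known for hyperbolic groups, $\mathrm{CAT}(0)$ groups, lattices in almost connected Lie groups, subgroups of $\GL_n(\Q)$, mapping class groups and $3$-manifold groups. It is also known for subgroups, finite products and free products of these. See \cite{Lu} for references.
\item For $\pi=(\Z/4\times\Z)*\Z$, the group $\Wh(\pi)\cong NK_1(\Z[\Z/4])^2$ is not finitely generated \cite{We}, while every finite subgroup of $\pi$ has trivial Whitehead group.
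\item Let $\pi=\Z/6\times\pi_1(\Sigma)$, with $\Sigma$ a closed orientable surface of genus at least two. Then $\Wh(\pi)\otimes\Q\cong H_2(\Sigma;K_{-1}(\Z[\Z/6]))\otimes\Q\cong\Q$; see \cite{LR} for such computations. Every amenable subgroup of $\pi$ lies in a copy of $\Z/6\times\Z$, whose Whitehead group is trivial (the Nil terms vanish by \cite{Ha}). Thus Theorem~\ref{thm:A} realises torsions that are not induced from any subgroup known to be good.
\end{itemize}
\end{example}

The link between assembly and $4$-manifolds is the following invariant.

\begin{definition}\label{def:growth}
Let $\cG$ be a locally finite graph with vertex set $\pi\times\{1,\dots,n\}$, invariant under left translation. Let $I_j$ be the set of vertices at distance at most $j$ from $\{1\}\times\{1,\dots,n\}$, and let $S_j=S_j(\cG)\subset\pi$ be its projection. Since $S_{j+k}\subset S_jS_k$, the \emph{growth rate} $\gr(\cG)=\lim_{j\to\infty}|S_j|^{1/j}$ exists.

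For $X\in\GL_n(\Z\pi)$, let $\cG(X)$ be the graph that joins $(g,i)$ to $(gh,l)$ whenever $h$ has nonzero coefficient in $X_{il}$ or in $(X^{-1})_{il}$. For $x$ in $K_1(\Z\pi)$ or $\Wh(\pi)$, let $\gr(x)\geq1$ be the infimum of $\gr(\cG(X))$ over all matrices $X$, of any size, that represent $x$.
\end{definition}

\begin{thmx}\label{thm:C}
Let $M$ be a $4$-manifold with arbitrary fundamental group $\pi$. If $x\in\Wh(\pi)$ has $\gr(x)<2^{1/8}$, then there is an $h$-cobordism $W\colon M\leadsto N$ with $\tau(W,M)=x$.
\end{thmx}

Theorem~\ref{thm:A} follows from this and Proposition~\ref{prop:growth}, which says that classes in the image of \eqref{eq:assembly} have growth rate one.

To prove Theorem~\ref{thm:C} we kill the unwanted perfect subgroup in the high-dimensional construction by a plus construction, Theorem~\ref{thm:plus}. For good groups this is \cite[\S 11.1]{FQ}. The obstacle in general is that discs in $M$ intersect each other, and the group elements of these intersections are arbitrary. They compound if one builds a grope one stage at a time. We instead rewrite each loop to be killed as a commutator of length $2^j$ \emph{before} doing surgery on it. All the null-homotopies that we need then lie in a bounded number of translates of one set, of size governed by $|S_j|$. They carry fewer than $2^j$ group elements, and this is enough to make the relevant spheres $\pi_1$-null.

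Comparing the length of a commutator with the number of available group elements is the idea behind the theorem of Freedman--Teichner \cite{FT1} and Krushkal--Quinn \cite{KQ} that groups of subexponential growth are good. Closest to our argument is its use for $\pi_1$-null surgery kernels, in arbitrary ambient manifolds, by Freedman--Teichner \cite{FT2} and Krushkal \cite{Kr03}.

\begin{remark}
We do not answer the smooth version of Question~\ref{q} posed in \cite{KP}: even if $M$ is smooth, we make no claim that $N$ is smoothable. Nor do we claim that $s$-cobordisms are products. The results of \cite{Kr26} and \cite{O} are not used.
\end{remark}

\tableofcontents

\section{Proof of Theorem~\ref{thm:C}}

We write $\gamma_1G=G$ and $\gamma_{k+1}G=[G,\gamma_kG]$ for the lower central series of a group, and $G^{(j)}$ for the derived series. Recall that $G^{(j)}\leq\gamma_{2^j}G$.

\subsection{A plus construction}

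\begin{theorem}\label{thm:plus}
Let $N$ be a $4$-manifold and let $q\colon\pi_1(N)\to\pi$ be a surjection whose kernel $P$ is normally generated by $x_1,\dots,x_n$. Let $\cG$ be a graph as in Definition~\ref{def:growth}. Let $P_i\leq P$ be the subgroup generated by all $\gamma x_l\gamma^{-1}$ such that $(q(\gamma),l)$ is at distance at most one from $(1,i)$. Suppose that
\[x_i\in[P_i,P_i]\ \text{ for all $i$},\qquad\text{and}\qquad \gr(\cG)<2^{1/4}.\]
Then there is a cobordism $W_+\colon N\leadsto N^+$ such that:
\begin{enumerate}[(i)]
\item the map $\pi_1(N)\to\pi_1(W_+)$ is identified with $q$;
\item $C_*(W_+,N;\Z\pi)$ is acyclic, with zero torsion;
\item the map $\pi_1(N^+)\to\pi_1(W_+)$ is an isomorphism.
\end{enumerate}
\end{theorem}

The proof rests on the following theorem, which holds for every fundamental group. A \emph{transverse pair} consists of two generically immersed $2$-spheres with trivial normal bundles, and a distinguished point where they meet. A finite collection of transverse pairs has \emph{algebraically trivial intersections} if all its other double points are paired by immersed Whitney discs. It is \emph{$\pi_1$-null} if every loop in its union is null-homotopic in the ambient manifold.

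\begin{theorem}[Freedman--Quinn {\cite[Theorem~6.1]{FQ}}; see also {\cite[\S 1]{Kr02}}]\label{thm:FQ}
Suppose given a $\pi_1$-null collection of transverse pairs in a $4$-manifold $V$, with algebraically trivial intersections. Then there is an $s$-cobordism $V\leadsto V'$ within which the collection is homotopic to a collection of transverse pairs in $V'$ that are locally flat and have no double points other than the distinguished ones.
\end{theorem}

We begin the proof of Theorem~\ref{thm:plus}. Let $N^\circ$ be the interior of $N$ with a point removed. It is smoothable \cite[\S 8.2]{FQ}, and we fix a smooth structure and a complete Riemannian metric on it. Let $\wh N\to N^\circ$ be the cover with fundamental group $P$ and deck group $\pi$. The hypothesis implies that $P$ is perfect, so $\wh N$ is orientable.

Lift $x_l$ to a based loop $\xi_l$ in $\wh N$, and for a vertex $u=(g,l)$ of $\cG$ put $\xi_u=g\xi_l$. The lift of $\gamma x_l\gamma^{-1}$ is freely homotopic to $\xi_{(q(\gamma),l)}$. Each relation $x_i\in[P_i,P_i]$ involves finitely many loops and one homotopy. So there is a connected, relatively compact open set $K\subset\wh N$ with the following property for each $i$.
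\begin{itemize}
\item[$(*)$] The set $K$ contains the loops $\xi_u$ for $u$ at distance at most one from $(1,i)$. If $R$ is the normal subgroup of $\pi_1(K)$ that they generate, then $\xi_i\in[R,R]$.
\end{itemize}
Let $K^+$ be the open $1$-neighbourhood of $K$. The set $\Theta=\{g\in\pi\mid K^+\cap gK^+\neq\emptyset\}$ is finite. Since $\gr(\cG)<2^{1/4}$, we can fix $j\geq1$ with
\begin{equation}\label{eq:j}
|\Theta|\cdot|S_j|^4<2^j.
\end{equation}
Put $O=S_jK\subset\wh N$.

\begin{lemma}\label{lem:deep}
The set $O$ is connected. There are based loops $y_1,\dots,y_r$ in $O$, each freely homotopic in $O$ to some $\xi_u$ with $u\in I_j$, and words $\omega_1,\dots,\omega_n$ in the $2^j$th term of the lower central series of the free group of rank $r$, such that $\omega_i(y_1,\dots,y_r)=\xi_i$ in $\pi_1(O)$.
\end{lemma}

\begin{proof}
If $(g,i)$ and $(g',l)$ are adjacent, then $\xi_{(g',l)}\subset gK\cap g'K$. Hence $O$ is connected. Let $Q$ be the normal subgroup of $\pi_1(O)$ generated by the $\xi_u$ with $u\in I_j$. We claim that $\xi_u\in Q^{(a)}$ for $u\in I_{j-a}$ and $0\leq a\leq j$. This is clear for $a=0$. Assume it for some $a<j$, and let $v=(g,i)\in I_{j-a-1}$. All vertices at distance at most one from $v$ lie in $I_{j-a}$, and $Q^{(a)}$ is normal in $\pi_1(O)$. So the translate of $(*)$ by $g$ gives $\xi_v\in Q^{(a+1)}$, proving the claim.

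In particular $\xi_i\in Q^{(j)}\leq\gamma_{2^j}Q$. Since $Q$ is generated by conjugates of the $\xi_u$, finitely many such conjugates suffice to express this for all $i$.
\end{proof}

\subsection{The surgeries}\label{sec:surgeries}
Perturb the $y_a$ so that they project to an embedded wedge of $r$ circles in $N^\circ$. Take nested regular neighbourhoods
\[U\subset U^+=U\cup(\partial U\times[0,2])\]
of this wedge. They lift homeomorphically to $\wh U\subset\wh U^+$, which contain the $y_a$, and so $U\cong\natural^r(S^1\times D^3)$. Choose $U^+$ so thin that $\wh U^+\subset O$, and that pushing the complement of the wedge in $U^+$ radially onto $\partial U^+$ moves points by less than $1$.

Let $\Sigma_1,\dots,\Sigma_r\subset\partial U$ be the belt spheres of the $1$-handles of $U$. Choose disjoint embedded circles $\eta_1,\dots,\eta_r,\rho_1,\dots,\rho_n$ in $\partial U$ such that $\eta_a$ meets $\Sigma_b$ transversely in $\delta_{ab}$ points and represents $y_a$, and $\rho_i$ represents the conjugacy class of $\omega_i$ in $\pi_1(U)$. The $\rho_i$ are null-homologous in $\partial U$. After crossing changes we may assume that their pairwise linking numbers vanish.

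Attach $5$-dimensional $2$-handles to $N\times I$ along the circles $\rho_i\times\{1\}\subset\partial U\times(0,2)$, framed by the zero framing of $\rho_i$ together with the collar direction. Use tubular neighbourhoods that lie in $\partial U\times(\tfrac12,2)$ and miss the annuli $\eta_a\times[0,2]$. Call the resulting cobordism $W_1\colon N\leadsto V$. As $\rho_i$ is freely homotopic to $x_i$, we have $\pi_1(V)\cong\pi_1(W_1)\cong\pi$.

The manifold $V$ contains $U$, and the belt spheres $C_1,\dots,C_n$ of the new handles. It also contains disjoint embedded discs $E_i$ with $E_i\cap U=\partial E_i=\rho_i$. The disc $E_i$ follows the collar $\rho_i\times[0,1]$ as far as the surgery, and then runs parallel to the core of the handle. It meets $C_l$ transversely in $\delta_{il}$ points. Write $C=\bigcup C_i$, $E=\bigcup E_i$ and $\rho=\bigcup\rho_i$. A regular neighbourhood of $U\cup E$ is obtained from $U$ by attaching $0$-framed $2$-handles along $\rho$. Hence
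\begin{equation}\label{eq:form}
\text{a regular neighbourhood of $U\cup E$ has zero intersection form.}
\end{equation}

Away from the boundary and the lifts of the deleted point, the universal cover $\wt V$ is obtained from $\wh N$ by performing the surgeries in every translate of $\wh U^+$. Let $\wt U$, $\wt C$ and $\wt E$ be the lifts that lie in the surgered copy of $\wh U^+$ itself.

\begin{lemma}\label{lem:ball}
There is an embedded $4$-ball $B\subset V$ containing $U$, with $\rho\subset\partial B$, such that $B\cap(C\cup E)$ is the disjoint union of $\rho$ and a finite collection $\Delta$ of disjoint properly embedded discs missing $U$. The lift $\wt B\supset\wt U$ meets $h(\wt C\cup\wt E)$ for fewer than $2^j$ elements $h\in\pi$.
\end{lemma}

\begin{proof}
We first find immersed discs bounded by the $\eta_a$. Denote lifts to $\wh U^+$ by hats. By Lemma~\ref{lem:deep}, $\wh\eta_a$ is homotopic in $O$ to $g\xi_l$ for some $g\in S_j$ and some $l$. In turn, $g\xi_l$ is homotopic in $gO$ to $g\wh\rho_l$. So there is a map of an annulus to $S_jO$ with boundary circles $\wh\eta_a\times\{2\}$ and $g\wh\rho_l\times\{2\}$. By general position it misses the preimage of the wedge of circles. Push it radially out of the interiors of all translates of $\wh U^+$. It then lies in $\wt V$, and also in
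\[A=S_jS_jK^+.\]
Complete it to a disc $\wt c_a$ with boundary $\wh\eta_a$, by adding $\wh\eta_a\times[0,2]$ and the disc that $g\wh\rho_l\times\{2\}$ bounds in the surgered copy of $g\wh U^+$, on the far side of the collar from $g\wh U$.

Let $Z=\wt U\cup\wt C\cup\wt E\cup\bigcup_a\wt c_a$. Every point of $Z$ is either a point of $A$, or lies in a copy of $D^2\times S^2$ that replaced a tube contained in $A$. So if $Z\cap hZ\neq\emptyset$, then $A\cap hA\neq\emptyset$, and $h$ belongs to
\[\Omega=S_jS_j\,\Theta\,S_j^{-1}S_j^{-1}.\]
By \eqref{eq:j} we have $|\Omega|<2^j$. As $Z$ is compact, the implication persists under small perturbations. We may therefore assume that the projections $c_a\subset V$ of the $\wt c_a$ are generically immersed and transverse to $C\cup E$. They meet $U\cup(\partial U\times[0,\frac12])$ exactly in the annuli $\eta_a\times[0,\frac12]$.

Next we make these discs disjoint and embedded. The spheres $\Sigma_b\times\{s\}$, for $0<s<\frac12$, are disjoint, embedded and framed, and $\Sigma_b\times\{s\}$ meets $c_a$ in $\delta_{ab}$ points. Use the Norman trick: remove each double point between a sheet of $c_a$ and a sheet of $c_b$, possibly with $a=b$, by tubing the first sheet along an arc in $c_b$ into a sphere $\Sigma_b\times\{s\}$. Use a different value of $s$ for each double point, and disjoint arcs that avoid $C\cup E$ and the other double points. This gives disjoint embedded discs $c_a'$ with $\partial c_a'=\eta_a=c_a'\cap U$.

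The only new intersections with $C\cup E$ are those of the spheres $\Sigma_b\times\{s\}$ with $E$. Suppose that a double point lifts to a point of $\wt c_a\cap h\wt c_b$. Then $h\in\Omega$, and the sphere tubed into $\wt c_a$ lies in the collar of $h\wt U$, so it meets no translate of $\wt C\cup\wt E$ other than the one by $h$. Therefore $\wt c_a'$ meets $h(\wt C\cup\wt E)$ only for $h\in\Omega$.

Let $B$ be the union of $U$ with thin tubular neighbourhoods of the $c_a'$. These are $2$-handles which cancel the $1$-handles of $U$, so $B$ is a ball. The discs of $\Delta$ are the fibres of these neighbourhoods over the points of $c_a'\cap(C\cup E)$.
\end{proof}

Give a disc of $\Delta$ the \emph{colour} $h\in\pi$ if its lift to $\wt B$ lies in $h(\wt C\cup\wt E)$. Fewer than $2^j$ colours occur. The next lemma is the nilpotency of coloured Milnor groups, as in \cite{FT1}; we include the short proof.

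\begin{lemma}\label{lem:finger}
There are finitely many finger moves in the interior of $B$, each between discs of the same colour, that change $\Delta$ to a collection $\Delta'$ such that every $\rho_i$ is null-homotopic in $B\sm\Delta'$.
\end{lemma}

\begin{proof}
Let $\Pi=\pi_1(B\sm\Delta)$, and let $\Pi_h$ be the normal subgroup generated by the meridians of the discs of colour $h$. As $B$ is simply connected, $\Pi$ is the product of the $\Pi_h$. The quotient of $\Pi$ by all the $[\Pi_h,\Pi_h]$ is a product of fewer than $2^j$ abelian normal subgroups. By Fitting's theorem it is nilpotent of class less than $2^j$.

Now $U\subset B\sm\Delta$, and $\rho_i$ lies in $\gamma_{2^j}\pi_1(U)$. So $\rho_i$ dies in this quotient. It is therefore a consequence of finitely many relations $[m,um'u^{-1}]=1$, where $u\in\Pi$ and $m,m'$ are meridians of discs of the same colour. A finger move between these two discs, guided by an arc representing $u$, changes the fundamental group of the complement by adding exactly this relation \cite[Lecture~I]{Ca}. Perform all these finger moves, along disjoint arcs.
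\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
The finger moves change $C_i$ and $E_i$ by regular homotopies, to $C_i'$ and $E_i'$. Choose generically immersed discs $F_i\subset B\sm\Delta'$ with boundary $\rho_i$, and let $D_i=E_i'\cup F_i$. Lift $C_i'$ and $E_i'$ to $\wt V$ by lifting the regular homotopies, and lift $F_i$ to $\wt B$. This gives spheres $\wt C_i'$ and $\wt D_i$.

We check that each double point of the collection $\{C_i',D_i\}$ lifts to a double point of these chosen lifts. There are three kinds.
\begin{itemize}
\item The points $C_i\cap E_i$, which we take as distinguished points, lift to $\wt C_i\cap\wt E_i$.
\item The double points among the $F_i$ lift to $\wt B$.
\item A finger move between two discs of colour $h$ lifts to a finger move in $h^{-1}\wt B$, where both discs lie in $\wt C\cup\wt E$.
\end{itemize}
So the union of the chosen lifts projects homeomorphically to the union of the $C_i'$ and $D_i$. Thus the collection is $\pi_1$-null, and every double point carries the trivial group element.

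We compute intersection numbers in $\wt V$. The sphere $\wt C_i'$ is homotopic to $\wt C_i$. Since $H_2(\wt B)=0$, the sphere $\wt D_i$ is homologous to the union of $\wt E_i$ with a surface in $\wt U$. With suitable orientations, and using \eqref{eq:form}, we find
\[\wt C_i'\cdot\wt C_l'=0,\qquad \wt C_i'\cdot\wt D_l=\delta_{il},\qquad \wt D_i\cdot\wt D_l=0\qquad\text{for all $i,l$}.\]
The $C_i'$ have trivial normal bundles. The normal Euler number of $D_i$ is even, because $\wt D_i\cdot\wt D_i=0$, so we can make it zero by adding local cusps to $F_i$. The signed count of self-intersections of each sphere is then zero. All double points other than the distinguished ones can now be paired by Whitney discs.

Theorem~\ref{thm:FQ} gives an $s$-cobordism $W_2\colon V\leadsto V'$ and disjoint embedded transverse pairs $(C_i'',D_i'')$ in $V'$, with $D_i''$ homotopic to $D_i$ in $W_2$. Attach $3$-handles along the $D_i''$ to obtain $W_3\colon V'\leadsto N^+$, and put $W_+=W_1\cup W_2\cup W_3$. Property (i) holds by construction. The $C_l$ are the belt spheres of the $2$-handles, and the $\Z\pi$-valued intersection numbers of the $D_i$ with the $C_l$ form the identity matrix. Since $W_2$ is an $s$-cobordism, $C_*(W_+,N;\Z\pi)$ is simple chain equivalent to the identity map of $\Z\pi^n$, placed in degrees $3$ and $2$. This gives (ii). Finally, each $D_i''$ has the geometrically dual sphere $C_i''$, so surgery on the $D_i''$ does not change the fundamental group. This gives (iii).
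\end{proof}

\subsection{The $h$-cobordism}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Represent $x$ by $X\in\GL_n(\Z\pi)$ with $\gr(\cG(X))<2^{1/8}$, and let $Y=X^{-1}$. Write $X_{il}(h)$ for the coefficient of $h$ in $X_{il}$. In the free product $\pi*\langle x_1,\dots,x_n\rangle$ form the words
\[r_i=\prod_{l=1}^n\prod_{h\in\pi}(hx_lh^{-1})^{X_{il}(h)},\]
with the factors in any order. Attach $n$ orientable $1$-handles to $M\times I$, corresponding to the $x_l$. The $r_i$ are then represented by disjoint orientation-preserving circles in the new boundary, and we attach $2$-handles along these. Call the result $W_0\colon M\leadsto N_0$. Seen from $N_0$ the handles have indices $3$ and $4$, so
\[\pi_1(N_0)\cong\pi_1(W_0)\cong\big(\pi*\langle x_1,\dots,x_n\rangle\big)/(r_1,\dots,r_n).\]
Let $q\colon\pi_1(N_0)\to\pi$ be the retraction that kills the $x_l$. The complex $C_*(W_0,M;\Z\pi)$, with coefficients given by $q$, is concentrated in degrees $2$ and $1$, and its differential has matrix $X$.

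Let $\cG$ be the graph that joins vertices at distance at most two in $\cG(X)$. Then $\gr(\cG)=\gr(\cG(X))^2<2^{1/4}$. The word
\[\prod_{l=1}^n\prod_{g\in\pi}(gr_lg^{-1})^{Y_{il}(g)}\]
is a word in letters $kx_mk^{-1}$ with $(k,m)$ at distance at most one from $(1,i)$ in $\cG$. The exponent sum of $kx_mk^{-1}$ is the coefficient of $k$ in $(YX)_{im}$. This is $1$ for $(k,m)=(1,i)$, and $0$ otherwise. The word is trivial in $\pi_1(N_0)$, so $x_i\in[P_i,P_i]$ in the notation of Theorem~\ref{thm:plus}.

That theorem provides $W_+\colon N_0\leadsto N$. Let $W=W_0\cup W_+$. By the Seifert--van Kampen theorem, the inclusions of both $M$ and $N$ in $W$ induce isomorphisms on fundamental groups. The complex $C_*(W,M;\Z\pi)$ is an extension of $C_*(W_+,N_0;\Z\pi)$ by $C_*(W_0,M;\Z\pi)$. It is therefore acyclic, with torsion $\pm[X]$, where the sign depends only on conventions. By Poincar\'e--Lefschetz duality $C_*(W,N;\Z\pi)$ is acyclic too, so $W$ is an $h$-cobordism. Since $\cG(X^{-1})=\cG(X)$, we may replace $X$ by its inverse if necessary to obtain $\tau(W,M)=x$.
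\end{proof}

\section{Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}}

The remaining step is algebraic.

\begin{proposition}\label{prop:growth}
For any group $\pi$, every $x\in K_1(\Z\pi)$ in the image of \eqref{eq:assembly} has $\gr(x)=1$.
\end{proposition}

We have $S_j(\cG(X\oplus X'))=S_j(\cG(X))\cup S_j(\cG(X'))$, so the classes of growth rate one are closed under addition. Induction from a subgroup does not change the sets $S_j$, so it preserves growth rate one.

We will represent $x$ by matrices that move basis elements only a short distance in a fixed complex. To turn this into a bound on growth, the complex must be locally finite, which $\cE\pi$ usually is not. We deal with this first. Actions on simplicial complexes are assumed to fix each simplex pointwise if they preserve it.

\subsection{Reduction to locally finite complexes}
Call a simplicial $G$-complex $Y$ \emph{admissible} if it is connected, locally finite and cocompact, with virtually cyclic stabilisers. The next lemma decomposes $\cE\pi$ by commensurability classes, in the manner of L\"uck and Weiermann \cite{LW}. It uses Bartels' theorem \cite[Theorem~1.3]{Ba03}: for every group $G$, the map $H^G_*(\underline EG)\to H^G_*(\cE G)$ is split injective, where $\underline EG$ is the classifying space for the family of finite subgroups.

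\begin{lemma}\label{lem:reduction}
Every class in the image of \eqref{eq:assembly} is a finite sum of classes in the images of maps $H_1^G(Y)\to K_1(\Z G)\to K_1(\Z\pi)$, with $G\leq\pi$ and $Y$ an admissible $G$-complex.
\end{lemma}

\begin{proof}
Take simplicial models $\cE=\cE\pi$ and $\underline E=\underline E\pi$. Let $\cE^\infty\subset\cE$ be the subcomplex of points with infinite stabiliser. An infinite subgroup of a virtually cyclic group has finite index. So in $\cE^\infty$, as in $\underline E$, the stabiliser of a simplex has finite index in the stabiliser of each of its faces. It follows that cocompact subcomplexes of $\cE^\infty$ and of $\underline E$ are locally finite. Every homology class is supported on a cocompact subcomplex, which has finitely many orbits of components. Using the induction isomorphisms $H^\pi_*(\pi\times_GY)\cong H^G_*(Y)$, it therefore suffices to show that
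\begin{equation}\label{eq:surj}
H_1^\pi(\underline E)\oplus H_1^\pi(\cE^\infty)\longrightarrow H_1^\pi(\cE)
\end{equation}
is surjective.

Let $Y$ be a component of $\cE^\infty$, with stabiliser $G$. The stabilisers of the points of $Y$ are all commensurable with one infinite cyclic group $\langle t\rangle$, and $G$ commensurates $\langle t\rangle$. Hence $Y$ is the increasing union of the contractible fixed sets $\cE^{\langle t^{m!}\rangle}$. A finite subgroup $H\leq G$ normalises $\langle t^{m!}\rangle$ for all large $m$, and then $\langle H,t^{m!}\rangle$ is virtually cyclic. So $Y^H$ is again an increasing union of contractible subcomplexes, and is contractible. Thus $\underline E\times Y$ is a model for $\underline EG$, while $\cE$ is a model for $\cE G$. By Bartels' theorem the composite
\[H^G_*(\underline E\times Y)\longrightarrow H^G_*(Y)\longrightarrow H^G_*(\cE)\]
is injective, and so is its first map. Summing over the orbits of components, we see that $H^\pi_*(\underline E\times\cE^\infty)\to H^\pi_*(\cE^\infty)$ is injective.

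The simplices of $\cE$ outside $\cE^\infty$ have finite stabilisers, so the projection induces an isomorphism $H^\pi_*(\underline E\times\cE,\underline E\times\cE^\infty)\cong H^\pi_*(\cE,\cE^\infty)$. Also $\underline E\times\cE$ is equivariantly homotopy equivalent to $\underline E$. We obtain a Mayer--Vietoris sequence
\[H_1^\pi(\underline E)\oplus H_1^\pi(\cE^\infty)\to H_1^\pi(\cE)\to H_0^\pi(\underline E\times\cE^\infty)\to H_0^\pi(\underline E)\oplus H_0^\pi(\cE^\infty).\]
Its last map is injective, so \eqref{eq:surj} is surjective.
\end{proof}

\subsection{Controlled representatives}
Fix an admissible $G$-complex $Y$, with its path metric $d$. Note that $G$ is finitely generated. We use the controlled description of assembly from \cite{BFJR} and \cite[\S 3]{BLR}, of which we need only the following.

There is an additive category $\cO^G(Y)$, the obstruction category. An object is a free $\Z G$-module with a $\Z$-basis that $G$ permutes freely. Each basis element $b$ has a \emph{position} $p(b)\in Y$ and a \emph{height} in $[1,\infty)$. Position is equivariant, height is invariant, and there are finitely many orbits of basis elements below any given height. Each morphism $\phi$ is a $\Z G$-linear map with these two properties.
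\begin{enumerate}[(a)]
\item If $b'$ occurs in $\phi(b)$, the heights of $b$ and $b'$ differ by at most a constant depending on $\phi$.
\item For each $\varepsilon>0$, if $b'$ occurs in $\phi(b)$ and the height of $b$ is large enough, then $d(p(b),p(b'))\leq\varepsilon$.
\end{enumerate}
Here (b) is what the equivariant continuous control condition gives when $Y$ is locally finite and cocompact. The objects of bounded height form a category equivalent to that of finitely generated free $\Z G$-modules. Its inclusion fits, with the assembly map for $Y$, into an exact sequence
\[H_1^G(Y)\longrightarrow K_1(\Z G)\longrightarrow K_1(\cO^G(Y)).\]

The next lemma is a converse to the algebraic thin $h$-cobordism theorem, of a kind known to experts; compare \cite{Ba16}. We give a proof, since it matters that $Y$ does not depend on $\varepsilon$.

\begin{lemma}\label{lem:control}
Let $x$ be in the image of $H_1^G(Y)\to K_1(\Z G)$, and let $\varepsilon>0$. Then $x$ is represented by some $X\in\GL_n(\Z G)$ for which there is a $G$-map $p\colon G\times\{1,\dots,n\}\to Y$ that sends adjacent vertices of $\cG(X)$ to points at distance at most $\varepsilon$.
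\end{lemma}

\begin{proof}
Represent $x$ by an automorphism $\alpha$ of an object $A$ of bounded height. Its class in $K_1(\cO^G(Y))$ vanishes, so after stabilisation $\alpha$ is a product of commutators of automorphisms. By the Whitehead lemma there is an object $Q=Q_1\oplus Q_2\oplus Q_3$, with $A$ a based summand of $Q_1$, on which
\[\alpha\oplus1=(1+\phi_1)\cdots(1+\phi_m).\]
Here each morphism $\phi_\nu$ maps one of the three summands to another, and vanishes on the remaining two. Let $w>0$ be a constant as in (a) for all the $\phi_\nu$. Choose $\lambda$ so large that $\lambda-2mw$ exceeds all heights in $A$, and that (b) holds for every $\phi_\nu$, with $\varepsilon/m$ in place of $\varepsilon$, at all heights at least $\lambda-2mw$.

Let $\phi_\nu'$ agree with $\phi_\nu$ on basis elements of height less than $\lambda$, and vanish on the others. Let $Q'$ be the span of the basis elements of height less than $\lambda+w$. It is finitely generated and free, and is preserved by $\alpha\oplus1$ and by each $\phi_\nu'$. On $Q'$ put
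\[\beta=(1+\phi_1')\cdots(1+\phi_m'),\qquad\delta=\beta^{-1}(\alpha\oplus1).\]
As $\beta$ is a product of elementary matrices, $\delta$ represents $x$.

Let $b$ be a basis element of $Q'$. If its height is less than $\lambda-mw$, then $\beta(b)=(\alpha\oplus1)(b)$, so $\delta^{\pm1}(b)=b$. Otherwise, every basis element that occurs in the computation of $\beta^{\pm1}(b)$ has height at least $\lambda-2mw$. Then $\delta^{\pm1}(b)=\beta^{\mp1}(b)$, and this involves only basis elements whose position is within $\varepsilon$ of $p(b)$. Take $X$ to be the matrix of $\delta$ with respect to orbit representatives of the basis.
\end{proof}

\subsection{Counting}
Control over $Y$ does not limit how fast a path in $\cG(X)$ moves within a stabiliser. The point of the next lemma is that this speed affects only a multiplicative constant.

\begin{lemma}\label{lem:count}
Let $\langle t\rangle$ be a cyclic subgroup commensurated by $G$, and let $S\subset G$ be finite. Write $T_\ell=\{t^a\mid|a|\leq\ell\}$. There is a constant $\kappa$ such that for all $\ell,m\geq1$,
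\[|(ST_\ell)^m|\leq3\ell\,\kappa^m.\]
\end{lemma}

\begin{proof}
Choose $e\geq1$ and $L\geq2$ such that $s^{-1}t^es\in T_L$ for all $s\in S$. Write an exponent $a$ as $c+be$, with $|c|<e$ and $|b|\leq|a|$. Then $t^as=t^cs(s^{-1}t^es)^b$, so $T_kS\subset T_eST_{Lk}$ for all $k$. Applying this repeatedly from left to right gives
\[(ST_\ell)^m\subset(ST_e)^{m-1}ST_{\ell(1+L+\dots+L^{m-1})}.\]
The right-hand side has at most $(|S|(2e+1))^m(2\ell L^m+1)$ elements. Take $\kappa=|S|(2e+1)L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
By Lemma~\ref{lem:reduction} and the remarks before it, we may assume that $x\in K_1(\Z G)$ comes from $H_1^G(Y)$, with $Y$ admissible. Fix a vertex $y_0\in Y$, and $R$ such that the translates of the $R$-ball about $y_0$ cover $Y$. Let $\langle t\rangle$ be a cyclic subgroup of finite index in the stabiliser of $y_0$, possibly trivial. Since $Y$ is connected and locally finite, $G$ commensurates $\langle t\rangle$, and
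\[\{g\in G\mid d(y_0,gy_0)\leq2R+1\}=S\langle t\rangle\]
for some finite set $S$. Let $\kappa$ be the constant of Lemma~\ref{lem:count}. It depends only on the choices made so far.

Given $k\geq1$, choose $X$ and $p$ as in Lemma~\ref{lem:control} with $\varepsilon=1/k$. Conjugating $X$ by a diagonal matrix of group elements, we may assume that each $p(1,i)$ is within $R$ of $y_0$. If $(g,l)$ is within $k$ steps of $(1,i)$ in $\cG(X)$, then $d(p(1,i),gp(1,l))\leq1$, and so $g\in S\langle t\rangle$. The set $S_k=S_k(\cG(X))$ is finite, so it lies in $ST_\ell$ for some $\ell$. Hence
\[|S_{mk}|\leq|(S_k)^m|\leq3\ell\,\kappa^m\qquad\text{for all }m\geq1.\]
Letting $m$ tend to infinity gives $\gr(\cG(X))\leq\kappa^{1/k}$. As $k$ was arbitrary, $\gr(x)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:growth} we have $\gr(x)=1<2^{1/8}$, so Theorem~\ref{thm:C} applies.
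\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Theorem~\ref{thm:A} gives the existence of $M_x$. For uniqueness, let $W\colon M\leadsto N$ and $W'\colon M\leadsto N'$ both have torsion $x$. We identify fundamental groups along the cobordisms, so that torsion is additive under concatenation. Apply Theorem~\ref{thm:A} to $N$ to obtain $W^-\colon N\leadsto M'$ with torsion $-x$. Then $W\cup W^-$ is an $s$-cobordism, and by the duality formula for torsion so is its reverse $M'\leadsto M$. Concatenating $W^-$, this reverse, and $W'$ gives an $h$-cobordism $N\leadsto N'$ with torsion $-x+0+x=0$.

Every manifold $h$-cobordant to $M$ is some $M_x$. If $M_x$ is $s$-cobordant to $M$, then appending the $s$-cobordism to $M\leadsto M_x$ gives an inertial $h$-cobordism with torsion $x$. Conversely, if there is an inertial $h$-cobordism with torsion $x$, then $M_x$ is $s$-cobordant to $M$ by uniqueness.
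\end{proof}

\end{document}
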